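# On infinite homomorphic images of the multiplicative group of a division algebra with a quadratic subfield

Claude

*Autonomous unpublished manuscript*

### Introduction

This paper concerns the following problem.

PROBLEM. *Let $D$ be a finite dimensional division algebra over an arbitrary field, and let $N$ be a noncentral normal subgroup of $D^\times$ with $D^\times/N$ nonabelian. Must $D$ have a nontrivial valuation? If $D^\times/N$ is simple, must $N$ contain $1+\mathfrak m_v$ for some nontrivial valuation $v$?*

Valuations may have any rank, and $\mathfrak m_v=\{x\in D: v(x)>0\}$.

Over a global field, the normal subgroups of $\mathrm{SL}_1(D)$ are described by the Margulis–Platonov conjecture. Margulis [6] showed that the noncentral ones have finite index, and the proof was completed by Segev [14] and Segev–Seitz [15]. The preprints [8] treat all simple simply connected groups over global fields.

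Over other fields, the known general results assume that $N$ has finite index. Rapinchuk and Segev [11] proved that such an $N$ is open for a valuation when the center is finitely generated and the commuting graph of $D^\times/N$ has diameter at least 4; see also [3]. Rapinchuk, Segev and Seitz [12] proved that all finite quotients of $D^\times$ are solvable. These arguments start from the equality $D=N-N$ of [16], whose proof needs finite index. In general, however, noncentral normal subgroups can have infinite index, and the quotients can be large. The closest results we know on infinite quotients are those of Rowen–Segev [13] and Rapinchuk–Rowen–Segev [10], on the normal closure of a pure element of a quaternion algebra.

We solve the Problem for every algebra containing a separable quadratic extension of its center. Call a nontrivial group *prime* if no two of its nontrivial normal subgroups, distinct or not, centralize each other. Nonabelian simple groups, finite or infinite, are prime.

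THEOREM A. *Let $D$ be a finite dimensional division algebra containing a separable quadratic extension of its center. Let $N$ be a noncentral normal subgroup of $D^\times$ such that $D^\times/N$ is prime. Then $1+\mathfrak m_v\subseteq N$ for some nontrivial valuation $v$ of $D$.*

THEOREM B. *Let $D$ be as in Theorem A. Every noncentral normal subgroup of $D^\times$ contains $[D^\times,D^\times]$ if and only if $D$ has no nontrivial valuation.*

COROLLARY C. *Let $D$ be as in Theorem A, and let $N$ be a noncentral normal subgroup such that $D^\times/N$ has no nontrivial abelian normal subgroup. Then $N=\bigcap_v N(1+\mathfrak m_v)$, where $v$ runs over the nontrivial valuations of $D$.*

There is no restriction on the center or its characteristic. The hypothesis on $D$ holds for all cyclic algebras of even degree. By primary decomposition and Albert's theorem on algebras of degree 4 [1, Ch. XI], it also holds for all algebras of degree $2m$ or $4m$ with $m$ odd. We do not settle the Problem for the remaining algebras, which include those of odd degree. The proofs use neither ergodic theory nor the classification of finite simple groups.

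The argument is arranged as follows. Section 1 fixes notation. In Section 2 we use factorizations in $D[t]$ to attach a group $\Delta_P$ to each irreducible polynomial $P$ over the center. Section 3 contains the main step, a descent on the degree of $P$. From a nonabelian quotient it produces a subgroup of $\mathrm{GL}_2(C)$ normalized by $D^\times$, where $C$ is the centralizer of the quadratic subfield. In Section 4 such a subgroup yields a notion of boundedness, and Theorem B follows in Section 5. In Section 6 we show that, for a prime quotient, $N$ contains all elements close to 1. Section 7 turns this into a valuation and proves Theorem A and Corollary C.

## 1. Notation and preliminaries

Throughout, $D$ has degree $n$ over its center $K$, and $L\subseteq D$ is a separable quadratic extension of $K$ with nontrivial automorphism $\ell\mapsto\bar\ell$. Thus $n$ is even and $K$ is infinite. Let $L^1=\{\ell/\bar\ell:\ell\in L^\times\}$, the group of elements of norm 1. Let $C$ be the centralizer of $L$; its center is $L$. Fix $j\in D^\times$ with $j\ell=\bar\ell j$ for all $\ell\in L$. Then $D=C\oplus jC$ and $j^2\in C$. Reduced traces and norms are denoted $\mathrm{Trd}$ and $\mathrm{Nrd}$.

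We put $G=D^\times$ and fix a noncentral normal subgroup $N$ of $G$. The image of $x\in G$ in $G^*=G/N$ is written $x^*$. The following observation is essentially [14, 2.1].

(1.1) *Let $x,y\in G$ be distinct, with $(x-y)^*$ central in $G^*$. Then $x^*$ and $y^*$ commute.*

*Proof.* Put $m=x-y$. Then $m^{-1}x=1+m^{-1}y$ commutes with $m^{-1}y$. ∎

(1.2) *Notation.* Let $A=D\otimes_KL$ act on $D$ by $(d\otimes\ell)\xi=d\xi\ell$. This identifies $A$ with the endomorphism ring of the right $C$-space $D$. Using the basis $1,j$, we have $A=M_2(C)$. We write $\hat d$ for $d\otimes1$, and $\ell$ for the scalar matrix $1\otimes\ell$. Thus
$$\hat\ell=\operatorname{diag}(\ell,\bar\ell)\qquad(\ell\in L).$$
The elementary matrices are $e_{12}(c)$ and $e_{21}(c)$, and they generate $\mathrm{SL}_2(C)$.

Let $a\mapsto\bar a$ be the automorphism $d\otimes\ell\mapsto d\otimes\bar\ell$ of $A$. Its fixed ring is $\hat D$, and $\bar a(\xi)=a(\xi j)j^{-1}$. It interchanges $\operatorname{diag}(1,0)$ and $\operatorname{diag}(0,1)$. For $g\in A^\times$ put $s(g)=g\bar g^{-1}$. Then
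$$s(\hat dg\hat d')=\hat d\,s(g)\,\hat d^{-1}\qquad(d,d'\in G).$$

(1.3) *Let $g\in A^\times$. Then $g\in\hat GL^\times$ if and only if $s(g)\in L$. If $s(g)\notin L$, then some $\hat G$-conjugate of $s(g)$ has nonzero $(1,2)$-entry.*

*Proof.* Clearly $s(\hat d\ell)=\ell/\bar\ell$. If $s(g)\in L$, it has norm 1, so it equals some $\ell/\bar\ell$. Then $g\ell^{-1}$ is fixed by the bar and lies in $\hat G$. If all $\hat G$-conjugates of $s(g)$ have zero $(1,2)$-entry, then $s(g)$ preserves $djC$ for all $d\in G$. So it preserves every line, and is a central scalar. ∎

(1.4) *Let $W\not\subseteq L$ be an $L$-subspace of $A$ stable under conjugation by $\hat G$. Then $W$ contains all elements of reduced trace $0$.*

*Proof.* Extend scalars to an algebraic closure. Since $\hat G$ is Zariski dense in $\mathrm{GL}_n$, the space $W$ becomes a $\mathrm{GL}_n$-stable space of matrices, not all scalar and hence not all diagonal. Decomposing it under the diagonal torus, we find an off-diagonal matrix unit in it. The conjugates of this matrix span the matrices of trace 0. ∎

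(1.5) *The group $L^1$ is infinite, and the ring $\mathbb Z[L^1]\cap K$ has field of fractions $K$.*

*Proof.* Fix $\beta\in L\setminus K$. For $x\in K$, the element $\mu=(x+\beta)/(x+\bar\beta)$ of $L^1$ satisfies $(\mu-1)^{-1}=(x+\bar\beta)/(\beta-\bar\beta)$. So $L^1$ is infinite and generates the field $L$. Write $x\in K$ as $a/b$ with $a,b\in\mathbb Z[L^1]$. Then $x=a\bar b/(b\bar b)$, and both $a\bar b$ and $b\bar b$ lie in $\mathbb Z[L^1]\cap K$. ∎

(1.6) THEOREM (see [2, Theorem 4.9]). *Let $C$ be an infinite division ring. A noncentral subgroup of $\mathrm{GL}_2(C)$ normalized by $\mathrm{SL}_2(C)$ contains $\mathrm{SL}_2(C)$.*

## 2. Good polynomials and the groups $\Delta_P$

Let $t$ be a central indeterminate. We use the elementary factorization theory of the principal ideal domain $D[t]$, due to Ore [9].

Let $P\neq t$ be a monic irreducible polynomial in $K[t]$, and put $E=K[t]/(P)$. The algebra $D_E=D[t]/(P)=D\otimes_KE$ is simple; let $S_P$ be its simple left module. For $0\ne\xi\in S_P$, let $f_\xi$ be the monic generator of the annihilator of $\xi$ in $D[t]$. Since $P\in D[t]f_\xi$, we have $f_\xi(0)\neq0$. Also $f_{d\xi}=df_\xi d^{-1}$ for $d\in G$.

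*Definitions.* We call $P$ *good* if $f_\xi(0)^*$ does not depend on $\xi$. This element is then central in $G^*$, and we denote it $z_P$. For any $P$, good or not, we put
$$\Delta_P=\{h\in D_E^\times: f_{h\xi}(0)^*=f_\xi(0)^*\text{ for all }\xi\neq0\}.$$

(2.1) (1) *$\Delta_P$ is a subgroup containing $E^\times$ and normalized by $G$.*

(2) *If $\Delta_P$ is transitive on $S_P\setminus\{0\}$, then $P$ is good.*

(3) *If $d\in G\cap\Delta_P$, then $d^*$ commutes with every $f_\xi(0)^*$.*

(4) *If $P$ is the minimal polynomial of $x\in G$, then $P$ is good if and only if $x^*$ is central in $G^*$.*

*Proof.* The first three assertions follow from the definitions and the formula for $f_{d\xi}$. In (4) we may take $S_P=D$, with $t$ acting as right multiplication by $x$. Then $f_\xi=t-\xi x\xi^{-1}$. ∎

(2.2) *Let $g\in D[t]$ be monic, and suppose that $Q\in D[t]g$ for some good $Q\neq P$. Then the image of $g$ in $D_E$ lies in $\Delta_P$.*

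*Proof.* For monic $h$ write $M(h)=D[t]/D[t]h$. The module $M(h_1h_2)$ has a submodule isomorphic to $M(h_1)$, with quotient $M(h_2)$. Suppose that $M(h)$ has $r$ composition factors, all isomorphic to $S_Q$. Factor $h$ into monic irreducibles. There are $r$ factors, each of the form $f_\eta$ with $\eta\in S_Q$. Hence $h(0)^*=z_Q^r$. This applies to $g$, because $Q$ annihilates $M(g)$.

The image of $Q$ in $D_E$ is invertible, so the image of $g$ is too. Let $0\ne\xi\in S_P$. Since $f_{g\xi}\,g$ annihilates $\xi$, we have
$$f_{g\xi}\,g=g'f_\xi$$
with $g'$ monic. By the Jordan–Hölder theorem, $M(g')$ and $M(g)$ have the same composition factors. So $g'(0)^*=g(0)^*$, and this element is central. Putting $t=0$ gives $f_{g\xi}(0)^*=f_\xi(0)^*$. ∎

## 3. The descent, and the construction of the group $\Delta$

Call a monic irreducible $P\in K[t]$ *split* if it is reducible over $L$. Equivalently, $P=p\bar p$ with $p\in L[t]$ monic and irreducible and $p\neq\bar p$.

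(3.1) *If every split polynomial is good, then $G^*$ is abelian.*

*Proof.* Let $Z$ be the inverse image of the center of $G^*$. By 2.1.4, $L^\times\subseteq Z$. Let $x\in C^\times$ have minimal polynomial $p$ over $L$, of degree $k$. For $\ell\in L^\times$, the minimal polynomial of $\ell x$ over $L$ has constant term $\ell^kp(0)$. As $L^1$ is infinite, we can choose $\ell$ so that this term is not in $K$. The minimal polynomial of $\ell x$ over $K$ is then split, so $\ell x\in Z$. Thus $C^\times\subseteq Z$.

Now let $x\in G\setminus C$. Then $D=C\oplus Cx$, so every element of $G\setminus C$ has the form $c_1(x-c)$ with $c_1\in C^\times$ and $c\in C$. By 1.1, $x^*$ commutes with $(x-c)^*$. Hence $x\in Z$. ∎

The next proof argues on the degree of a closed point of the line, as in the computation of the $K$-groups of $K(t)$ in [7, §2]. Its main point is that the pencil spanned by $p$ and $\bar p$ contains reducible polynomials.

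(3.2) THEOREM. *Suppose that $G^*$ is nonabelian. Then there is a subgroup $\Delta\le A^\times$ with the following properties.*

(1) *$\Delta$ contains $L^\times$, is normalized by $\hat G$, and is not contained in $\hat GL^\times$.*

(2) *$\Delta$ does not contain $\mathrm{SL}_2(C)$.*

(3) *There is $\beta\in L\setminus K$ such that $g(1)^*$ commutes with $\beta^*$ for all $g\in\Delta$.*

(4) *If $G^*$ is prime, then $\Delta\cap\hat G\subseteq\hat N$.*

*Proof.* By 3.1 there is a split polynomial that is not good. Choose one, $P=p\bar p$, of least degree $2k$. Identify $E$ with $L[t]/(p)$, and let $\alpha$ be the class of $t$. Then $p(\alpha)=0\neq\bar p(\alpha)$, and
$$A\subseteq D_E=M_2(C_E),\qquad\text{where } C_E=C\otimes_LE.$$
Put $\Delta=\Delta_P\cap A^\times$. This group contains $L^\times$ and is normalized by $\hat G$. The elements $f_\xi(0)^*$ generate a nontrivial normal subgroup of $G^*$, so (4) follows from 2.1.3.

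*Case 1: $k=1$.* Here $p=t-\beta$ with $\beta\in L\setminus K$, and $D_E=A$, $S_P=D$, $f_\xi=t-\xi\beta\xi^{-1}$. Taking $\xi=1$ in the definition of $\Delta_P$ gives (3), and 2.1.2 gives (2). Let $y\in N\setminus K$. Its minimal polynomial is good, hence different from $P$. By 2.2, $\Delta$ contains the image $1\otimes\beta-y\otimes1$ of $t-y$. This is not a pure tensor, so (1) holds.

*Case 2: $k\ge2$.* Split polynomials of degree 2 are good, so (3) holds for every $\beta\in L\setminus K$. A polynomial $q\in L[t]\subseteq D[t]$ has image $\operatorname{diag}(q(\alpha),\bar q(\alpha))$ in $D_E$. We claim:

(∗) If $q\in L[t]$ is monic and its irreducible factors have degree less than $k$, then $\operatorname{diag}(q(\alpha)/\bar q(\alpha),1)\in\Delta_P$.

We may assume that $q$ is irreducible. If $q=\bar q$ there is nothing to prove. Otherwise $q\bar q$ is split, and is good by the minimality of $k$. Then (∗) follows from 2.2 and 2.1.1.

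The polynomial $p(X)\bar p(Y)-\bar p(X)p(Y)$ is nonzero, and the pairs $(\gamma,\bar\gamma)$ with $\gamma\in L$ are Zariski dense in $L^2$. Also $p$ and $\bar p$ have no roots in $L$. So we can choose $\gamma\in L$ such that $\lambda=p(\gamma)/\bar p(\gamma)\in L^\times$ satisfies $\lambda\bar\lambda\neq1$. Put
$$q=\frac{p-\lambda\bar p}{1-\lambda}.$$
This polynomial is monic of degree $k$ and vanishes at $\gamma$, so (∗) applies to it. Since $p(\alpha)=0$,
$$\nu:=\frac{q(\alpha)}{\bar q(\alpha)}=-\lambda\,\frac{1-\bar\lambda}{1-\lambda}$$
lies in $L$. Hence $g=\operatorname{diag}(\nu,1)$ lies in $\Delta$. As $\nu\bar\nu=\lambda\bar\lambda\ne1$, the matrix $s(g)=\operatorname{diag}(\nu,\bar\nu^{-1})$ is not scalar. By 1.3 this proves (1).

Suppose that (2) fails. Take $\beta\in L\setminus K$ and put $\theta=(\alpha-\beta)/(\alpha-\bar\beta)$. Then $L[\theta]=E$, and $\operatorname{diag}(\theta,1)\in\Delta_P$ by (∗). Conjugating $e_{12}(C)$ and $e_{21}(C)$ by powers of this matrix shows that $\Delta_P$ contains $e_{12}(C_E)$ and $e_{21}(C_E)$. Write $C_E=M_r(D_0)$ with $D_0$ a division algebra, so that $S_P=D_0^{2r}$. Taking commutators, we find that $\Delta_P$ contains all elementary matrices of $\mathrm{GL}_{2r}(D_0)$. So it is transitive on $S_P\setminus\{0\}$, and $P$ is good, a contradiction. ∎

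## 4. Overgroups of $\hat G$ and bounded sets

In this section $H$ is a subgroup of $A^\times$ properly containing $\hat GL^\times$. The situation is a noncommutative analogue of that of overgroups of a nonsplit torus in $\mathrm{GL}_2$; compare [5].

Let $B$ be the stabilizer in $H$ of the vector $1\in D$. Its elements have the form $b=\left(\begin{smallmatrix}1&b_{12}\\0&b_{22}\end{smallmatrix}\right)$. Let $\mathcal O$ be the subring of $C$ generated by the entries $b_{22}$ with $b\in B$, and put $\mathfrak o=\mathcal O\cap K$. Since $\hat\ell\,\ell^{-1}\in B$ for $\ell\in L^\times$, we have $L^1\subseteq\mathcal O$.

(4.1) (1) *Let $g\in H$ and $d=g^{-1}(1)$. Then $b=g\hat d$ lies in $B$ and has the same second column as $s(g)$.*

(2) *For $b\in B$, $\beta\in L^\times$ and $c\in C$,*
$$b^{-1}\hat\beta b\hat\beta^{-1}=e_{12}\big((\beta/\bar\beta-1)b_{12}\big),\qquad b^{-1}e_{12}(c)\,b=e_{12}(cb_{22}).$$

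(3) *The ring $\mathfrak o$ has field of fractions $K$, and $\mathcal O$ spans $C$ over $K$.*

*Proof.* In (1), clearly $b(1)=1$. Hence $\bar b(j)=b(j^2)j^{-1}=j$, and $s(g)(j)=b\bar b^{-1}(j)=b(j)$. Part (2) is a matrix computation.

The first part of (3) follows from 1.5. For the second, take $g\in H\setminus\hat GL^\times$. By (1), the $(2,2)$-entries of all $\hat G$-conjugates of $s(g)$ lie in $\mathcal O$. By 1.3 and 1.4, the $L$-span of these conjugates contains $\operatorname{diag}(-c,c)$ for all $c\in C$. So $\mathcal O$ spans $C$ over $L$. As $L^1\subseteq\mathcal O$, it also spans $C$ over $K$. ∎

*Definitions.* A subset $Y\subseteq A$ is *bounded* if $\epsilon Y\subseteq M_2(\mathcal O)$ for some nonzero $\epsilon\in\mathfrak o$. A subset $Y\subseteq D$ is bounded if $\hat Y$ is. A statement holds *for small $\epsilon$* if it holds for all nonzero $\epsilon$ in some nonzero ideal of $\mathfrak o$.

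Finite sets are bounded, by 4.1.3. If $Y$ and $Y'$ are bounded, so are $Y+Y'$, $YY'$ and $\mathfrak oY$. Every $L$-linear map $A\to A$ is a sum of maps $a\mapsto a_1aa_2$, and therefore preserves boundedness. In particular, a set is bounded if and only if its coordinates in an $L$-basis of $A$ form a bounded set of scalars.

(4.2) *If $Y\subseteq A$ is bounded, then so is $\bigcup_{d\in G}\hat dY\hat d^{-1}$.*

*Proof.* Take $g\in H\setminus\hat GL^\times$, and let $\Sigma$ be the set of $\hat G$-conjugates of $s(g)$. Put $\pi=\operatorname{diag}(0,1)$. By 4.1.1, $\pi\Sigma\pi$ is bounded. The elements $a\in A$ for which $\mathrm{Trd}(\Sigma a)$ is bounded form an $L$-subspace, stable under $\hat G$ and containing $\pi A\pi$. Now $\pi A\pi$ is noncentral and contains elements of nonzero reduced trace. By 1.4 the subspace is $A$. Hence $\Sigma$ is bounded.

The elements of $A$ with bounded $\hat G$-class form an $L$-subalgebra, stable under $\hat G$ and containing $s(g)$. By 1.4 it contains the elements of reduced trace 0, so it is $A$. To finish, expand the elements of $Y$ in an $L$-basis of $A$. ∎

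(4.3) COROLLARY. *Fix a $K$-basis of $D$. There is a nonzero $\epsilon\in\mathfrak o$ such that, for all $d\in G$, the matrix of $\mathrm{Ad}(d):x\mapsto dxd^{-1}$ has entries in $\epsilon^{-1}\mathfrak o$.*

(4.4) *Let $H_0$ be a normal subgroup of $H$ containing $e_{12}(m)$ for some $m\neq0$. Let $Y\subseteq A$ be a bounded set of elements of square zero. Then $1+\epsilon Y\subseteq H_0$ for small $\epsilon$.*

*Proof.* By 4.1.2, $e_{12}(m\mathcal O)\subseteq H_0$. Choose a nonzero $\epsilon_0\in\mathfrak o$ with $\epsilon_0m^{-1}\in\mathcal O$. Then $e_{12}(\epsilon_0\mathcal O)\subseteq H_0$.

A nonzero $y\in Y$ has kernel and image equal to a line $dC$ with $d\in G$. So $1+\hat d^{-1}y\hat d=e_{12}(c_y)$ for some $c_y\in C$. By 4.2, for small $\epsilon$ we have $\epsilon c_y\in\epsilon_0\mathcal O$ for all $y$. Then $1+\epsilon y=\hat d\,e_{12}(\epsilon c_y)\,\hat d^{-1}\in H_0$. ∎

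## 5. The proof of Theorem B

Suppose first that $D$ has a nontrivial valuation $v$. Choose a commutator $u\neq1$, and let
$$J=\{x\in D:v(x)>\max(0,v(u-1))\}.$$
Then $1+J$ is a normal subgroup of $G$ not containing $u$. The set $J$ is a nonzero ideal of the valuation ring. If it were central, the valuation ring would be central too, and $D$ would be commutative. So $1+J$ is noncentral.

Conversely, suppose that $G^*$ is nonabelian. Take $\Delta$ as in 3.2, and apply Section 4 to $H=\Delta\hat G$.

(5.1) $\mathfrak o\neq K$.

*Proof.* By 1.3 and 4.1, $H$ contains some $e_{12}(m)$ with $m\ne0$. If $\mathfrak o=K$, then $\mathcal O=C$ and every set is bounded. By 4.4, $H$ then contains $\mathrm{SL}_2(C)$. Since $\Delta$ is a noncentral normal subgroup of $H$, Theorem 1.6 gives $\mathrm{SL}_2(C)\le\Delta$. This contradicts 3.2.2. ∎

Thus $\mathfrak o$ is not a field, and we may take $\epsilon$ in 4.3 to be a nonunit. Choose a valuation $w$ of an algebraic closure of $K$ that is nonnegative on $\mathfrak o$ and has $w(\epsilon)>0$. Every eigenvalue of every $\mathrm{Ad}(d)$ has value at least $-w(\epsilon)$.

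Let $\lambda,\lambda'$ be roots of the reduced characteristic polynomial of $d\in G$. For each integer $k$, $(\lambda/\lambda')^k$ is an eigenvalue of $\mathrm{Ad}(d^k)$. Hence $w(\lambda/\lambda')$ lies in the convex subgroup
$$\{\eta: k|\eta|\le w(\epsilon)\text{ for all }k\geq1\}$$
of the value group. This subgroup does not contain $w(\epsilon)$. Factoring it out gives a valuation $w'$, nontrivial on $K$, for which all the roots attached to $d$ have one common value $v(d)$.

Since $nv(d)=w'(\mathrm{Nrd}\,d)$, the map $v$ is a homomorphism. The roots attached to $1+d$ are the elements $1+\lambda$, so $v(1+d)\ge\min(0,v(d))$ for $d\ne-1$. Thus $v$ is a nontrivial valuation of $D$, and Theorem B is proved. ∎

## 6. The proof that $N$ contains the elements close to 1

From now on $G^*$ is prime. Its center is trivial, so $K^\times\subseteq N$. We repeatedly use the following fact: if two normal subsets of $G$ commute elementwise modulo $N$, then one of them lies in $N$.

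Take $\Delta$ as in 3.2, put $H=\Delta\hat G$, and keep the notation of Section 4. The group $H_0=\Delta\hat N$ is normal in $H$.

(6.1) *$H_0\cap\hat G=\hat N$, and $H_0$ contains $e_{12}(m)$ for some $m\neq0$.*

*Proof.* The first assertion follows from 3.2.4. By 3.2.1 and 1.3, there is $g\in\Delta$ with $s(g)_{12}\neq0$. Put $d=g^{-1}(1)$ and $b=g\hat d$, so that $b_{12}\ne0$ by 4.1.1. For $\beta$ as in 3.2.3, $d$ commutes with $\beta$ modulo $N$. Hence $b$ commutes with $\hat\beta$ modulo $H_0$. Now apply 4.1.2. ∎

(6.2) *Let $X$ be a conjugacy class of $G$ whose elements have reduced trace $1$, and let $Y\subseteq D$ be bounded. For small $\epsilon$, the elements*
$$x^{-1}x'\qquad(x,x'\in X,\ \ x'-x\in\epsilon Y)$$
*commute with one another modulo $N$.*

*Proof.* Write $O(1)$ for a matrix lying in a bounded set that depends only on $X$ and $Y$, and $O(\epsilon)$ for $\epsilon\,O(1)$. By 4.2, $\hat x^{\pm1}=O(1)$ for $x\in X$.

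Write $x=a+jc$ with $a,c\in C$, so that $a$ is the $(1,1)$-entry of $\hat x$. Each element of $jC$ has the form $\beta y-y\beta$ with $\beta\in L$ and $y\in jC$, so it has reduced trace 0. Thus $\mathrm{Trd}_D(a)=1$. The $K$-linear map $\mathrm{Trd}_D:D\to D$ has the form $y\mapsto\sum_i r_iyr_i'$ for fixed $r_i,r_i'\in D$. Therefore
$$a^{-1}=\sum_i(a^{-1}r_ia)\,r_i'.$$
By 4.2, $\hat a^{-1}=O(1)$. Taking $(1,1)$-entries, we see that $a^{-1}\in\epsilon_1^{-1}\mathcal O$ for a fixed nonzero $\epsilon_1\in\mathfrak o$.

Factor $\hat x=x_-x_0x_+$, with $x_-\in e_{21}(C)$, $x_0$ diagonal and $x_+\in e_{12}(C)$. The $(2,2)$-entry of $x_0^{-1}$ equals that of $\hat x^{-1}$. Hence the entries of the three factors and of their inverses are fixed noncommutative polynomials in $a^{-1}$ and the entries of $\hat x^{\pm1}$. So these six matrices are $O(1)$.

Factor $\hat x'=x_-'x_0'x_+'$ in the same way. We have $\hat x'-\hat x=O(\epsilon)$. By the identity $y'^{-1}-y^{-1}=y'^{-1}(y-y')y^{-1}$, each of the six matrices changes by $O(\epsilon)$ when $x$ is replaced by $x'$. Now
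$$\hat x^{-1}\hat x'=h_1\tau h_2,$$
where
$$\tau=x_0^{-1}x_0',\qquad h_1=(x_0x_+)^{-1}(x_-^{-1}x_-')(x_0x_+),\qquad h_2=\tau^{-1}x_+^{-1}\tau x_+'.$$
Here $\tau^{\pm1}=1+O(\epsilon)$, and each $h_i-1$ is $O(\epsilon)$ and has square zero. By 6.1 and 4.4, $h_1,h_2\in H_0$ for small $\epsilon$. So $\tau$ lies in $H$ and is congruent to $\hat x^{-1}\hat x'$ modulo $H_0$.

We finish with Whitehead's lemma. By 4.4 there is a nonzero $\epsilon_0\in\mathfrak o$ such that $H_0$ contains $e_{12}(\epsilon_0\mathcal O)$ and $e_{21}(\epsilon_0\mathcal O)$. Suppose that $u^{\pm1}\in1+\epsilon_0^2\mathcal O$, and write $u=1+\epsilon_0r$. The identity
$$e_{12}(r)\,e_{21}(\epsilon_0)=e_{21}(\epsilon_0u^{-1})\operatorname{diag}(u,u^{-1})\,e_{12}(u^{-1}r)$$
shows that $\operatorname{diag}(u,u^{-1})\in H_0$. For small $\epsilon$ this applies to both diagonal entries of $\tau$. So, modulo $H_0$, each $\hat x^{-1}\hat x'$ is congruent both to a matrix $\operatorname{diag}(\ast,1)$ and to a matrix $\operatorname{diag}(1,\ast)$. Any two such elements therefore commute modulo $H_0$. Since $H_0\cap\hat G=\hat N$, the assertion follows. ∎

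*Definition.* A subset $Y\subseteq D$ is *null* if $1+Y\subseteq N\cup\{0\}$.

(6.3) THEOREM. *If $Y\subseteq D$ is bounded, then $\epsilon Y$ is null for small $\epsilon$.*

*Proof.* By 4.2 we may assume that $Y$ is stable under conjugation. For each $d\in G$ there is $u$ with $\mathrm{Trd}(u)\neq0$ and $\mathrm{Trd}(du)\neq0$. So $G$ is generated by its elements of nonzero reduced trace. As $K^\times\subseteq N\neq G$, there is a conjugacy class $X\not\subseteq N$ whose elements have reduced trace 1.

Put $Z=(1+\epsilon Y)\setminus\{0\}$. For $z=1+\epsilon y\in Z$ and $x\in X$, the element $x'=zxz^{-1}$ satisfies
$$x'-x=\epsilon(yx-x'y)\in\epsilon(YX-XY).$$
The set $YX-XY$ is bounded. By 6.2, for small $\epsilon$ the normal subset $\{x^{-1}zxz^{-1}:x\in X,\ z\in Z\}$ commutes with itself modulo $N$, and so lies in $N$. Thus $X$ and $Z$ commute modulo $N$. Since $X\not\subseteq N$, we get $Z\subseteq N$. ∎

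## 7. The construction of the valuation and the proof of Theorem A

We keep the hypotheses of Section 6. Products of subsets of $D$ are taken elementwise.

(7.1) *Let $\mathfrak a,\mathfrak b\subseteq D$ be stable under conjugation, with $\mathfrak a=-\mathfrak a$. If $\mathfrak a\mathfrak b$ is null, then $\mathfrak a$ or $\mathfrak b$ is null.*

*Proof.* It suffices to show that $1+a$ and $1+b$ commute modulo $N$ for all $a\in\mathfrak a\setminus\{-1\}$ and $b\in\mathfrak b\setminus\{-1\}$. This is clear if $a=0$ or $ab=1$. Otherwise
$$(1+a)-a(1+b)=1-ab\in N.$$
By 1.1, $1+a$ commutes with $a(1+b)$ modulo $N$. It also commutes with $a$. ∎

Let $U=\{u\in G:\mathrm{Nrd}\,u=1\}$. This group contains $[G,G]$ and $-1$. Define
$$\mathfrak m=\{y\in D: yU\text{ is null}\},\qquad V=\{0\}\cup\{a\in G:a^{-1}\notin\mathfrak m\}.$$
Both sets are stable under multiplication by $U$. In particular, whether a product belongs to either set does not depend on the order of its factors.

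(7.2) $\mathfrak m\neq\{0\}$.

*Proof.* Fix a $K$-basis of $D$. A monomial of degree $n$ in the coordinates of $x\in G$, divided by $\mathrm{Nrd}\,x$, is a regular function on $\mathrm{PGL}_1(D)$. The map $\mathrm{Ad}$ embeds this group as a closed subvariety of $\mathrm{End}_K(D)$. So the function is a polynomial over $K$ in the entries of $\mathrm{Ad}(x)$. By 4.3, the monomials of degree $n$ in the coordinates of elements of $U$ form a bounded set.

Let $Y$ be the set of all products $\pm u_1\cdots u_n$ in which $u_1,\dots,u_n$ are conjugates of one element $u\in U$. Expanding $u$ in the basis and applying 4.2 to the basis vectors, we see that $Y$ is bounded. By 6.3, $\epsilon^nY$ is null for some nonzero $\epsilon\in\mathfrak o$.

For $u\in U$, let $\mathfrak a$ be the set of conjugates of $\pm\epsilon u$. Then $\mathfrak a^n$ is null, so $\mathfrak a$ is null by repeated use of 7.1. Hence $\epsilon\in\mathfrak m$. ∎

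The first assertion below says that $\mathfrak m$ is strongly prime, in the sense used for commutative domains in [4].

(7.3) (1) *If $ab\in\mathfrak m$, then $a\in\mathfrak m$ or $b\in\mathfrak m$.*

(2) *There is no $y\in G$ with both $y$ and $y^{-1}$ in $\mathfrak m$.*

(3) *$VV\subseteq V$, $V\mathfrak m\subseteq\mathfrak m$, $U\cup\mathfrak m\subseteq V$ and $1+\mathfrak m\subseteq N$.*

(4) *There is no $y\in D$ with both $y$ and $1-y$ in $\mathfrak m$.*

*Proof.* Part (1) is 7.1 applied to $aU$ and $bU$.

For the rest, note that $U\not\subseteq N$, since $G^*$ is nonabelian. Suppose that $y^{\pm1}\in\mathfrak m$, and let $a\in yU$. Either $a=-1$, or $a=(1+a)(1+a^{-1})^{-1}$. In both cases $a\in N$. So $yU\subseteq N$, whence $U\subseteq N$, a contradiction. This proves (2).

By (2), $U\cup\mathfrak m\subseteq V$ and $-1\notin\mathfrak m$; the latter gives $1+\mathfrak m\subseteq N$. By (1), $VV\subseteq V$. If $0\ne a\in V$ and $y\in\mathfrak m$, then (1) applied to $y=a^{-1}(ay)$ gives $ay\in\mathfrak m$. This proves (3).

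Suppose that $y,1-y\in\mathfrak m$, and let $1\neq u\in U$. If $u-1\in V$, then $a=y(u-1)$ and $b=(1-y)(u-1)$ lie in $\mathfrak m$. Since $u=1+a+b$,
$$u=(1+a)(1-u^{-1}b)^{-1}\in N.$$
If $u-1\notin V$, then $c=(u-1)^{-1}$ and $uc$ lie in $\mathfrak m$. Hence $uc=1+c\in N$ and $-c=1-uc\in N$, so again $u\in N$. Thus $U\subseteq N$, a contradiction. ∎

*Proof of Theorem A.* Let $a\in V$. If $1+a\notin V$, then $y=(1+a)^{-1}\in\mathfrak m$ and $1-y=ay\in\mathfrak m$, contrary to 7.3.4. So $1+V\subseteq V$.

By 7.3.2, $V$ contains $x$ or $x^{-1}$ for every $x\in G$. For nonzero $a,b\in V$ we have
$$a+b=a(1+a^{-1}b)=b(1+b^{-1}a),$$
and one of these two expressions shows that $a+b\in V$. Thus $V$ is a valuation ring of $D$, stable under conjugation. Its set of nonunits is $\mathfrak m$. The associated valuation $v:G\to G/V^\times$ is nontrivial by 7.2, and $1+\mathfrak m_v\subseteq N$ by 7.3.3. ∎

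*Proof of Corollary C.* Let $N$ be as in the corollary and let $x_0\in G\setminus N$. We use the usual construction of a prime avoiding a given element. If $x_i\notin N$, then its normal closure is nonabelian modulo $N$. So $x_i$ has a conjugate $x_i'$ with $x_{i+1}=[x_i,x_i']\notin N$. Let $N'$ be maximal among the normal subgroups that contain $N$ and contain no $x_i$.

A normal subgroup properly containing $N'$ contains $x_i$ for all large $i$. Hence so does the commutator of any two such subgroups, and $G/N'$ is prime. By Theorem A, $N'$ contains $N(1+\mathfrak m_v)$ for some nontrivial valuation $v$. Therefore $x_0\notin N(1+\mathfrak m_v)$. ∎
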